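\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[text={6.5in,9in},centering]{geometry}
\usepackage{hyperref}

\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Algebraic integrability of $p$-closed foliations of small slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

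\begin{abstract}
We prove the conjecture of Ekedahl, Shepherd-Barron and Taylor for foliations on surfaces whose volume is small compared to the contribution of their singular points. This covers all foliations of slope less than $4$ with reduced singularities and no invariant rational curve. In this range, closedness under $p$-th powers for infinitely many primes is enough, and for that statement the constant $4$ is optimal. The proof rests on an analogue of the Severi inequality for foliations. We also obtain criteria for foliations by curves on projective spaces and for foliations with an algebraic leaf.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Consider a foliation by curves $\sF$ on a smooth projective variety $X$, both defined over a number field. When $\sF$ is algebraically integrable, almost all of its reductions are $p$-closed, that is, closed under $p$-th powers. Ekedahl, Shepherd-Barron and Taylor conjectured the converse (\cite[Conjecture F]{esbt}). Already on surfaces, their conjecture contains the Grothendieck--Katz conjecture in rank two.

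No arithmetic is needed if the canonical class $K_\sF$ is not pseudo-effective (\cite{bm}, \cite{bost}). Bost proved the algebraicity of leaves with the Liouville property, and with it the conjecture for invariant foliations on algebraic groups (\cite{bost}). Lam and Litt treated many isomonodromy foliations (\cite{ll}). In corank one, Liu recently proved the conjecture for foliations with a compact leaf (\cite{liu1}), for transversely affine foliations, and for foliations with canonical singularities and nef anti-canonical class (\cite{liu2}). We prove it under a numerical hypothesis, which allows $K_\sF$ to be ample and presupposes neither a transverse structure nor an algebraic leaf.

Suppose that $X$ is a surface and that $\sF$ has reduced singularities. For a singular point $P$, put $\beta(P):=\frac{1}{ab}$ if the ratio of the eigenvalues at $P$ is $-\frac ba$ with $a$ and $b$ coprime positive integers, and $\beta(P):=0$ otherwise. Let
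$$\delta(\sF):=\sum_P\beta(P),$$
where $P$ runs through the singular points that lie on no $\sF$-invariant rational curve.

\begin{thm}\label{thm:slope}
Let $\sF$ be a foliation with reduced singularities on a smooth projective surface over a number field. Assume that $\delta(\sF)>2\vol(K_\sF)$. Then the following conditions are equivalent.
\begin{enumerate}
\item The foliation $\sF$ is algebraically integrable.
\item The foliation $\sF$ is $p$-closed for almost all primes.
\item The foliation $\sF$ is $p$-closed for infinitely many primes.
\end{enumerate}
\end{thm}

When there is no invariant rational curve, $\vol(K_\sF)$ and $\delta(\sF)$ are the Chern numbers $c_1^2(\sF)$ and $c_2(\sF)$ of L\"u and Tan (\cite{lt}). The hypothesis then says that the slope $12c_1^2/(c_1^2+c_2)$ is less than $4$. For a non-isotrivial semistable fibration of genus $g\ge2$ the slope is at least $4-\frac4g$, and this value is attained (\cite{xiao}, \cite{ch}), so that leaves of every genus $g\ge 2$ occur below slope $4$. The implication $(3)\Rightarrow(1)$ fails in slope exactly $4$ (Example \ref{exmp:sharp}).

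Theorem \ref{thm:slope} follows from an inequality for complex foliations, Theorem \ref{thm:severi}. For the foliation defined by a holomorphic $1$-form, this is the Severi inequality $K_X^2\ge4\chi(\sO_X)$, proved by Manetti for ample $K_X$ (\cite{manetti}) and by Pardini in general (\cite{pardini}).

\medskip

Part of the argument works in any dimension. If the eigenvalues at a singular point $P$ are a non-zero multiple of a primitive integer vector $(w_1,\ldots,w_n)$, put $H(P):=\max_i|w_i|$. Otherwise put $H(P):=+\infty$.

\begin{thm}\label{thm:projective}
Let $\sF$ be a foliation by curves of degree $d$ on $\bP^n$, defined over a number field, with finitely many singular points. If
$$\sum_P\frac1{H(P)}>d^n-1,$$
then the three conditions in Theorem \ref{thm:slope} are equivalent for $\sF$.
\end{thm}

Recall that $\sF$ has $d^n+\cdots+d+1$ singular points, counted with multiplicity. Our last result extends Liu's theorem on compact leaves, in dimension two, to invariant curves that pass through singular points.

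\begin{thm}\label{thm:curve}
Let $\sF$ be a foliation with reduced singularities on a smooth projective surface $X$ over a number field $K$, and assume that $\sF$ is $p$-closed for almost all primes. Let $C\subset X_{\overline K}$ be a smooth irreducible invariant curve, and let $m$ be the order of its holonomy group, which is finite by \cite{liu1}. If $C^2\ge0$, or if $K_\sF-\frac{1}{m|C^2|}C$ is not pseudo-effective, then $\sF$ is algebraically integrable.
\end{thm}

Intersecting with the pull-back of a line gives a criterion involving a single invariant plane curve.

\begin{cor}
Let $\sF$ be a foliation of degree $d$ on $\bP^2$ over a number field $K$, $p$-closed for almost all primes, and let $C$ be an irreducible invariant curve over $\overline K$. Choose a reduction of singularities on which the strict transform $C'$ of $C$ is smooth, and let $m$ be the order of the holonomy group of $C'$. If $\deg C>(d-1)\,m\,|C'^2|$, then $\sF$ has a rational first integral.
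\end{cor}

We do not prove the conjecture in general. In particular, we obtain nothing new on the Grothendieck--Katz conjecture, and Theorem \ref{thm:slope} makes no use of the singular points lying on invariant rational curves.

\subsection{Outline}
Section \ref{sec:prelim} fixes notation and recalls two consequences of $p$-closedness, due to McQuillan and to Liu. Section \ref{sec:leading} contains the main estimate. As in \cite{bost} and \cite{bm}, we filter sections on $X\times X$ by their order of vanishing along the leaves. The additional observation is that their leading terms vanish to high order at the linearizable singular points. Theorem \ref{thm:slope} is proved in Section \ref{sec:slope}, and the other two theorems in Section \ref{sec:other}.

\section{Notation and preliminary facts}\label{sec:prelim}

\subsection{Conventions}
Every number field comes with an embedding in $\bC$, and geometric notions refer to the associated complex variety. The ambient variety $X$ has dimension $n\ge2$. A curve is rational if its normalization is $\bP^1$.

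\subsection{Foliations}
Let $X$ be either a smooth projective variety or a normal projective surface with quotient singularities. A \emph{foliation} on $X$ is a saturated subsheaf $\sF\subset T_X$ of rank one. Its \emph{canonical class} is the $\bQ$-Cartier divisor class given by $\sO_X(-K_\sF)\cong\sF$. A foliation on $\bP^n$ has \emph{degree} $d$ if $\sF\cong\sO(1-d)$.

A \emph{singular point} of $\sF$ is a smooth point of $X$ at which a local generator $v$ of $\sF$ vanishes. Its \emph{eigenvalues} are those of the linear part of $v$. On a surface, the singular point is \emph{reduced} if some eigenvalue is non-zero and the ratio of the eigenvalues is not a positive rational number. The foliation is \emph{algebraically integrable} if its general leaf is algebraic.

\begin{fact}\label{fact:open}
If the leaf through every point of some non-empty Euclidean open set is algebraic, then $\sF$ is algebraically integrable. Indeed, invariant curves form countably many algebraic families, and one of these dominates $X$ by Baire's theorem.
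\end{fact}

\begin{fact}[\cite{mcquillan}, see also {\cite[Chapters 5 and 8]{brunella}}]\label{fact:nef}
Let $\sF$ be a foliation with reduced singularities on a smooth complex projective surface $X$, with $K_\sF$ pseudo-effective. There is a birational morphism $X\to X_0$, contracting only invariant rational curves, onto a projective surface with cyclic quotient singularities, such that the induced foliation $\sF_0$ has nef canonical class and $K_{\sF_0}^2=\vol(K_\sF)$.
\end{fact}

\subsection{Linear points}
We call a singular point $P$ \emph{linear} if, in suitable formal coordinates $x_1,\ldots,x_n$ at $P$, the foliation is generated by
$$S=w_1x_1\partial_{x_1}+\cdots+w_nx_n\partial_{x_n},$$
where the $w_i$ are non-zero integers with no common factor. We fix such coordinates, and write $\nu_P$ for the monomial valuation with $\nu_P(x_i)=|w_i|$. Note the absolute values. This valuation does not change if the $x_i$ are replaced by regular functions that agree with them to high order.

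Given a finite set $Z$ of linear points, let $\pi\colon Y\to X$ be the weighted blow-up of the points $P\in Z$ with weights $|w_1|,\ldots,|w_n|$. The exceptional divisor $E_P$ over $P$ is prime, and $\ord_{E_P}=\nu_P$. We put $E:=\sum_{P\in Z}E_P$.

If $n=2$, then $E_P^2=-1/|w_1w_2|$. Moreover, let $\phi\colon T\to X$ be the normalization of a curve, and let $t\in\phi^{-1}(P)$. The local intersection number at $t$ of $E_P$ with the lift of $\phi$ to $Y$ is
\begin{equation}\label{eq:mu}
\mu_t:=\min_{i=1,2}\frac{\ord_t(x_i\circ\phi)}{|w_i|}.
\end{equation}

\subsection{Reduction modulo primes}
Let $X$ be smooth over a number field $K$, and choose models of $X$ and $\sF$ over a localization of the ring of integers. For a prime $\fp$ of $K$ of residue characteristic $p$, we say that $\sF$ is \emph{$p$-closed at $\fp$} if $v\wedge v^p\equiv0\pmod\fp$ for the local generators $v$ of $\sF$. Being $p$-closed for almost all primes, or for infinitely many primes, does not depend on the models and is preserved by finite extensions of $K$.

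The next lemma goes back to McQuillan (\cite[Proposition II.1.3]{mcquillan}; see also \cite[Theorem 4.1(1)]{druel}). We include a proof, since we need it for an infinite set of primes.

\begin{lemma}\label{lemma:linear}
Let $P$ be an isolated singular point of $\sF$ whose eigenvalues $\lambda_1,\ldots,\lambda_n$ are not all zero.
\begin{enumerate}
\item If $\sF$ is $p$-closed for almost all primes, then $(\lambda_1:\cdots:\lambda_n)\in\bP^{n-1}(\bQ)$.
\item If $(\lambda_1:\cdots:\lambda_n)\in\bP^{n-1}(\bQ)$ and $\sF$ is $p$-closed for infinitely many primes, then $P$ is linear.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $K$ so that $P$ and the $\lambda_i$ are defined over $K$. Take formal coordinates over $K$ in which a generator $v$ is in Poincar\'e--Dulac normal form. Thus $v=S+N$, where $S=\sum\lambda_ix_i\partial_{x_i}$, $[S,N]=0$, and the linear part of $N$ is strictly triangular. Let $\fm$ be the maximal ideal at $P$, and fix $k\ge3$. The derivation $N$ is nilpotent on $\sO_{X,P}/\fm^k$. For almost all $\fp$, this algebra, its coordinates and the three derivations can be reduced modulo $\fp$, and $v^p=S^p+N^p=S^p$ on the reduction. If $\sF$ is $p$-closed at such a prime, then
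\begin{equation}\label{eq:modp}
v(x_i)\,\lambda_j^p\,x_j\equiv v(x_j)\,\lambda_i^p\,x_i\pmod{(\fp,\fm^k)}\quad\text{for all }i,j.
\end{equation}

For (1), scale $v$ so that $\lambda_i=1$ for some $i$. The coefficient of $x_ix_j$ in \eqref{eq:modp} gives $\lambda_j^p\equiv\lambda_j$ for almost all $\fp$. Hence $\lambda_j\in\bQ$ by Chebotarev's theorem.

For (2), scale $v$ so that the $\lambda_i$ are integers with no common factor. Then \eqref{eq:modp} says that $v\wedge S$ vanishes modulo $(\fp,\fm^k)$ for infinitely many $\fp$, and hence modulo $\fm^k$. As $k$ is arbitrary, $v\wedge S=0$. The coefficients of $v$ have no common factor, because $P$ is an isolated zero. Therefore $S=gv$ for a formal power series $g$, and $g(0)\ne0$ since $S$ has a non-zero linear part. So $S$ generates $\sF$ formally. In particular its zero is isolated, and no $\lambda_i$ vanishes.
\end{proof}

The \emph{holonomy group} of an invariant curve on a surface means that of the leaf obtained by removing the singular points.

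\begin{lemma}[Liu, \cite{liu1}]\label{lemma:holonomy}
Assume that $X$ is a surface and that $\sF$ is $p$-closed for almost all primes. Then the holonomy group of an irreducible invariant curve $C\subset X_{\overline K}$ is finite and cyclic.
\end{lemma}

\begin{proof}
Shrinking $X$ and enlarging $K$, we may assume that $X$ is affine, with \'etale coordinates $x,y$ such that $C=\{y=0\}$, and that $\sF$ has a generator $v$ with $v(x)=1$. Then $v^p(x)=0$, and so $v^p\equiv0$ modulo almost all primes. Since $x|_C$ is \'etale, the ring $\sO(X)/(y^{k+1})$ is an $\sO(C)$-algebra in a unique way compatible with $x$. The derivation $v$ defines a connection on the free $\sO(C)$-module $(y)/(y^{k+1})$, which is triangular in the basis $y,\ldots,y^k$, and almost all of whose $p$-curvatures vanish. Such a connection has finite monodromy, by the solvable case of the Grothendieck--Katz conjecture (\cite[Theorem 2.9]{bost}, \cite{andre}).

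Its horizontal sections are the $k$-jets of the local first integrals that vanish on $C$. Hence, for every $k$, the $k$-jets of the holonomy maps form a finite group. A jet of finite order with linear part $1$ is trivial. So the linear part embeds the holonomy group in $\bC^*$, with finite image.
\end{proof}

\section{Leading terms at linear points}\label{sec:leading}

From now on $X$ is a smooth complex projective variety or a complex projective surface with quotient singularities. The purpose of this section is to prove the following positivity statement.

\begin{prop}\label{prop:positivity}
Let $\sF$ be a foliation on $X$ which is not algebraically integrable. Let $Z$ be a finite set of linear points, with weighted blow-up $\pi\colon Y\to X$ and exceptional divisor $E$.
\begin{enumerate}
\item The class $\pi^*K_\sF-E$ is pseudo-effective.
\item If $n=2$ and $B'$ is the strict transform of a non-invariant irreducible curve $B\subset X$, then $\big(\pi^*K_\sF-\frac12E\big)\cdot B'\ge0$.
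\end{enumerate}
\end{prop}

We treat both assertions together. Let $\phi\colon T\to X$ be the identity of $X$ in case (1), and the normalization of $B$ in case (2). Let $T^\circ$ be the inverse image of the smooth locus of $X$. Fix very ample line bundles $A$ on $X$ and $A_T$ on $T$, with $A_T=A$ in case (1). For $\ell\ge1$, put
$$V_\ell:=H^0\big(T\times X,A_T^{\otimes\ell}\boxtimes A^{\otimes\ell}\big).$$
Let $s\in V_\ell$. Trivialize $A_T$ and $A$ locally, and let a local generator $v$ of $\sF$ act on the second variable. This gives local functions
$$s_j(t):=(v^js)(t,\phi(t))$$
on $T^\circ$. The \emph{order} of $s$ is the least $k$ such that $s_k\not\equiv0$, or $+\infty$ if there is none. For units $u$ and $g$, the difference $(uv)^k(gs)-u^kg\,v^ks$ is a combination of the $v^js$ with $j<k$. Hence the order does not depend on the choices. If $s$ has finite order $k$, the functions $s_k$ glue to a non-zero section
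$$\lambda(s)\in H^0\Big(T^\circ,A_T^{\otimes\ell}\otimes\phi^*\big(A^{\otimes\ell}\otimes\sO_X(kK_\sF)\big)\Big),$$
which we call the \emph{leading term} of $s$.

In case (1), the closure of the divisor of $\lambda(s)$ is an effective divisor linearly equivalent to $kK_\sF+2\ell A$. In case (2), we claim that
\begin{equation}\label{eq:degree}
\sum_{t\in T^\circ}\ord_t\lambda(s)\le k\,K_\sF\cdot B+\ell\,(\deg A_T+A\cdot B).
\end{equation}
To see this, choose $r\ge1$ with $rK_\sF$ Cartier. Near a singular point, $X$ has a smooth finite cover which is \'etale in codimension one. On this cover the foliation has a holomorphic generator $\tilde v$, and $\tilde v^{\otimes r}$ generates the pull-back of $\sO_X(-rK_\sF)$. After a ramified change of parameter, $\phi$ lifts to the cover, and $\tilde v^ks$ is holomorphic along the lift. Thus $\lambda(s)^{\otimes r}$ has no pole on $T\setminus T^\circ$, and \eqref{eq:degree} follows.

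The first lemma is the dimension count of \cite{bost} and \cite{bm}.

\begin{lemma}\label{lemma:order}
If $\sF$ is not algebraically integrable, then for every $c>0$ there exist $\ell\ge1$ and $s\in V_\ell$ of finite order $k>c\ell$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $c$. Let $V_\ell^k\subset V_\ell$ be the subspace of sections of order at least $k$. The leading term is injective on $V_\ell^k/V_\ell^{k+1}$. For $k\le c\ell$, it follows that this quotient has dimension $O(\ell^{\dim T})$, uniformly in $k$. In case (1), choose $e\ge 1$ such that $eA-K_\sF$ is effective, and bound the dimension by $h^0\big(X,(ek+2\ell)A\big)$. In case (2), use that the order of a leading term at a fixed point is $O(\ell)$, by \eqref{eq:degree}. The quotient is zero for $k>c\ell$. Hence the subspace $V_\ell^\infty$ of sections of infinite order has codimension $O(\ell^{\dim T+1})$.

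Choose $t_0\in T^\circ$ such that $\sF$ is regular at $\phi(t_0)$ and, in case (2), transverse to $\phi$ at $t_0$. Let $W\subset T\times X$ be the Zariski closure of the image of the map
$$(t,\theta)\longmapsto\big(t,\exp(\theta v)(\phi(t))\big),$$
defined on a small polydisc around $(t_0,0)$. Then $W$ is irreducible and dominates $T$, and $V_\ell^\infty$ is the space of sections vanishing on $W$. The bound above shows that the Hilbert polynomial of $W$ has degree at most $\dim T+1$. So the general fiber of $W\to T$ is a curve, and the leaf through $\phi(t)$ is algebraic for all $t$ in a non-empty Euclidean open set. In both cases, these leaves cover a non-empty Euclidean open subset of $X$. This contradicts Fact \ref{fact:open}.
\end{proof}

\begin{lemma}\label{lemma:vanishing}
Let $s\in V_\ell$ have finite order $k$, let $P$ be a linear point, and let $t\in\phi^{-1}(P)$. Then $\nu_P(\lambda(s))\ge k$ in case (1), and $\ord_t\lambda(s)\ge\frac12k\mu_t$ in case (2).
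\end{lemma}

\begin{proof}
Let $\tau$ be a system of formal coordinates on $T$ at $t$; in case (1), take $\tau_i=x_i\circ\phi$. View $s$ as an element of $\bC[[\tau,x]]$, and put $\phi_i:=x_i\circ\phi$. Up to a unit, the leading term can be computed with the formal generator $S=\sum w_ix_i\partial_{x_i}$. Since $\phi_i(0)=0$, we can form
$$G(\tau,z):=s\big(\tau,z^{w_1}\phi_1(\tau),\ldots,z^{w_n}\phi_n(\tau)\big)=\sum_\gamma G_\gamma(z)\,\tau^\gamma,$$
and each $G_\gamma$ is a Laurent polynomial in $z$. For every $j$ we have
$$\big((z\partial_z)^jG\big)(\tau,1)=(S^js)(\tau,\phi(\tau)).$$
Therefore every $G_\gamma$ vanishes to order at least $k$ at $z=1$, and $\lambda(s)$ is a unit times $\sum_\gamma\big((z\partial_z)^kG_\gamma\big)(1)\,\tau^\gamma$. Now a non-zero Laurent polynomial whose exponents lie in an interval of length $L$ vanishes at $z=1$ to order at most $L$. It remains to bound the exponents in $G_\gamma$.

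In case (1), they have the form $\sum w_ie_i$ with $0\le e_i\le\gamma_i$. They lie in an interval of length $\sum|w_i|\gamma_i=\nu_P(\tau^\gamma)$. Hence $G_\gamma=0$ whenever $\nu_P(\tau^\gamma)<k$.

In case (2), $\gamma$ is an integer. A monomial of $s$ of degree $e_i$ in $x_i$ contributes to $G_\gamma$ only if $\sum e_i\ord_t\phi_i\le\gamma$. By \eqref{eq:mu}, this implies $\big|\sum w_ie_i\big|\le\gamma/\mu_t$. So the exponents lie in an interval of length $2\gamma/\mu_t$, and $G_\gamma=0$ whenever $\gamma<\frac12k\mu_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:positivity}]
Let $s\in V_\ell$ have finite order $k\ge1$. In case (1), Lemma \ref{lemma:vanishing} shows that
$$\pi^*K_\sF-E+\frac{2\ell}k\,\pi^*A$$
is the class of an effective $\bQ$-divisor. In case (2), the same lemma and \eqref{eq:degree} give
$$\frac12\,E\cdot B'\le K_\sF\cdot B+\frac\ell k\,(\deg A_T+A\cdot B).$$
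By Lemma \ref{lemma:order}, the ratio $\ell/k$ can be taken arbitrarily small. Both assertions follow.
\end{proof}

\begin{rem}
The correction term in Proposition \ref{prop:positivity} (2) is analogous to the Green function on the dual graph that enters Zhang's admissible dualizing sheaf for a family of curves (\cite{zhang}).
\end{rem}

\section{Proof of Theorem \ref{thm:slope}}\label{sec:slope}

The geometric part of Theorem \ref{thm:slope} is the following inequality.

\begin{thm}\label{thm:severi}
Let $\sF$ be a foliation with reduced singularities on a smooth complex projective surface $X$, and assume that $\sF$ is not algebraically integrable. Let $Z$ be a set of linear points, none of which lies on an invariant rational curve. Then
$$\sum_{P\in Z}\beta(P)\le2\vol(K_\sF).$$
\end{thm}

\begin{proof}
Since the singularities are reduced, $\sF$ is formally generated at each $P\in Z$ by $ax\partial_x-by\partial_y$, with $a$ and $b$ coprime positive integers depending on $P$. In particular $E_P^2=-\beta(P)$.

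\medskip
\noindent\textit{Step 1.} Proposition \ref{prop:positivity} (1), applied to the empty set, shows that $K_\sF$ is pseudo-effective. The morphism $X\to X_0$ of Fact \ref{fact:nef} is an isomorphism near $Z$, and the image of $Z$ meets no invariant rational curve of $X_0$. We replace $X$ by $X_0$. Thus $X$ has quotient singularities, $K_\sF$ is nef, and we must show that $\sum_{P\in Z}\beta(P)\le2K_\sF^2$.

\medskip
\noindent\textit{Step 2.} We prove that $Q:=\pi^*K_\sF-\frac12E$ is nef. We have $Q\cdot E_P=\frac12\beta(P)>0$. Let $B\subset X$ be an irreducible curve, with strict transform $B'$. If $B$ is not invariant, then $Q\cdot B'\ge0$ by Proposition \ref{prop:positivity} (2). If $B$ is disjoint from $Z$, then $Q\cdot B'=K_\sF\cdot B\ge0$.

Suppose that $B$ is invariant and meets $Z$. Its normalization $\phi\colon T\to X$ then has genus $g\ge1$. Let $e$ be the cardinality of $\phi^{-1}(Z)$. The only invariant formal branches of $ax\partial_x-by\partial_y$ are the two axes. By \eqref{eq:mu}, each point of $\phi^{-1}(Z)$ contributes $\frac1a$ or $\frac1b$ to $E\cdot B'$. Hence $E\cdot B'\le e$.

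Choose $r\ge1$ with $rK_\sF$ Cartier. Evaluating $1$-forms on generators of $\sF$ gives a non-zero rational map $(\Omega^1_T)^{\otimes r}\dashrightarrow\phi^*\sO_X(rK_\sF)$. It has no poles, because a vector field tangent to a curve lifts to the normalization of that curve (\cite{seidenberg}); at a singular point of $X$, apply this on the local smooth cover. It vanishes to order at least $r$ at each point of $\phi^{-1}(Z)$. Therefore
$$K_\sF\cdot B\ge2g-2+e\ge e,$$
and $Q\cdot B'\ge\frac e2>0$.

\medskip
\noindent\textit{Step 3.} The class $\pi^*K_\sF-E$ is pseudo-effective by Proposition \ref{prop:positivity} (1), and $Q$ is nef. Hence
$$0\le\Big(\pi^*K_\sF-\frac12E\Big)\cdot\big(\pi^*K_\sF-E\big)=K_\sF^2-\frac12\sum_{P\in Z}\beta(P).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
The implication $(1)\Rightarrow(2)$ holds in any dimension. Indeed, an algebraically integrable foliation has $n-1$ rational first integrals with independent differentials. They keep this property modulo almost all primes, and they are killed by both $v$ and $v^p$. The implication $(2)\Rightarrow(3)$ is clear.

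Assume (3). By Lemma \ref{lemma:linear} (2), every singular point with $\beta(P)>0$ is linear. If $\sF$ were not algebraically integrable, Theorem \ref{thm:severi} would give $\delta(\sF)\le2\vol(K_\sF)$, contrary to the hypothesis.
\end{proof}

\begin{exmp}\label{exmp:sharp}
Let $J$ be an elliptic curve over $\bQ$, with a non-zero invariant vector field $\partial$ defined over $\bQ$. On $J\times J$, consider $v=\partial_1+\sqrt2\,\partial_2$. Its leaves are not algebraic, since $\sqrt2\notin\mathrm{End}(J_\bC)\otimes\bQ$. The foliation it generates is $p$-closed at almost all primes that split in $\bQ(\sqrt2)$.

Let $L$ be a sufficiently ample line bundle on $J\times J$. A general curve $R\in|2L|$ is smooth and has $R^2=4L^2$ points of tangency with $v$, all simple. Let $f\colon X\to J\times J$ be the double cover branched along $R$, and let $\sF$ be the induced foliation. Then $X$ contains no rational curve, and $K_\sF=f^*L$. The singular points of $\sF$ lie above the points of tangency, and each has a local first integral $x^2+y^2$. Hence
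$$\delta(\sF)=4L^2=2\vol(K_\sF).$$
So Theorem \ref{thm:severi} is sharp, and $(3)\Rightarrow(1)$ in Theorem \ref{thm:slope} requires the strict inequality.
\end{exmp}

\begin{rem}
Suppose that $X$ contains no rational curve, and that $\sF$ is defined by a holomorphic $1$-form with non-degenerate zeros and is not algebraically integrable. Then $K_\sF=K_X$, and $\sF$ has $c_2(X)$ singular points, all linear with $\beta=1$. Theorem \ref{thm:severi} reads $c_2(X)\le2K_X^2$, which is the Severi inequality by Noether's formula.
\end{rem}

\section{Proofs of Theorems \ref{thm:projective} and \ref{thm:curve}}\label{sec:other}

Under condition (3), every singular point with $H(P)<+\infty$ is linear, by Lemma \ref{lemma:linear} (2). Theorem \ref{thm:projective} therefore follows from the next statement.

\begin{prop}\label{prop:projective}
Let $\sF$ be a foliation of degree $d$ on $\bP^n_\bC$ with finitely many singular points, and let $Z$ be the set of its linear points. If $\sF$ is not algebraically integrable, then $\sum_{P\in Z}1/H(P)\le d^n-1$.
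\end{prop}

\begin{proof}
We use case (1) of Section \ref{sec:leading}, with $A=\sO(1)$. Let $s\in V_\ell$ have finite order $k\ge1$. The divisor $D$ of $\lambda(s)$ has degree $k(d-1)+2\ell$. By Lemma \ref{lemma:vanishing}, its multiplicity at $P\in Z$ is at least $k/H(P)$.

Let $q$ be a general section of the globally generated bundle $T_{\bP^n}(-1)$. Let $\Gamma$ be the locus where the map $\sO(-d)\oplus\sO\to T_{\bP^n}(-1)$ given by $\sF$ and $q$ has rank at most one. It contains the singular points of $\sF$, and all its components have dimension at least one. Away from the singular points, $\Gamma$ is the zero locus of the image of $q$ in the rank $n-1$ bundle $(T_{\bP^n}/\sF)(-1)$, which is generated by such images. Hence $\Gamma$ is a curve, and none of its components lies in $D$. By the Porteous formula (\cite[Theorem 14.4]{fulton}), $\Gamma$ is the support of an effective cycle whose degree is the coefficient of $h^{n-1}$ in $(1-h)^{-1}(1-dh)^{-1}$, namely $1+d+\cdots+d^{n-1}$. B\'ezout's theorem gives
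$$\sum_{P\in Z}\frac k{H(P)}\le\big(k(d-1)+2\ell\big)\big(1+d+\cdots+d^{n-1}\big).$$
Divide by $k$ and apply Lemma \ref{lemma:order}.
\end{proof}

\begin{rem}
Equality occurs in Proposition \ref{prop:projective}. A very general member of Lins Neto's family of plane foliations of degree $4$ has no rational first integral. It has $12$ radial points, and $9$ points with a local first integral $x^3y$ (\cite{linsneto}). Here $12+\frac93=4^2-1$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Assume that $\sF$ is not algebraically integrable. We show that $C^2<0$ and that $K_\sF-\frac1{m|C^2|}C$ is pseudo-effective. We use case (1) of Section \ref{sec:leading}. Let $s\in V_\ell$ have finite order $k\ge1$. Choose a point $o\in C$ at which $\sF$ is regular, and which lies on no component of the divisor of $\lambda(s)$ other than $C$.

\medskip
\noindent\textit{Step 1.} By Lemma \ref{lemma:holonomy}, there are analytic coordinates $(\theta,t)$ at $o$ such that $\sF$ is generated by $\partial_\theta$, $C=\{t=0\}$, and the holonomy group acts on $t$ through the group of all $m$-th roots of unity. The first integral $t^m$ then extends along the regular part of $C$ as a single-valued function $f$.

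Let $P\in C$ be a singular point. It is linear by Lemma \ref{lemma:linear}, and since it is reduced, it has a non-constant formal first integral. By \cite[Th\'eor\`eme A]{mm}, it has a holomorphic one. So there are analytic coordinates $(x,y)$ at $P$ in which $C=\{y=0\}$ and $x^by^a$ is a first integral, with $a$ and $b$ coprime. On a transversal $\{x=x_0\}$, the function $f$ is invariant under the local holonomy $y\mapsto e^{-2i\pi b/a}y$, and is thus a convergent series in $y^a$. Hence $f$ is a convergent series in $x^by^a$, and extends across $P$. We obtain a holomorphic first integral $f$ on a neighborhood $U$ of $C$.

\medskip
\noindent\textit{Step 2.} Let $\sigma(t)$ be the point with coordinates $(0,t)$. Trivialize $A$ near $o$ on the first factor of $X\times X$. After shrinking $U$, the formula
$$\Phi(z):=\prod_{u^m=f(z)}s(\sigma(u),z)$$
defines a holomorphic section of $A^{\otimes m\ell}$ on $U$. Near $o$, it is the product of the functions
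$$\Phi_\zeta(\theta,t):=s\big(\sigma(\zeta t),(\theta,t)\big),\qquad\zeta^m=1.$$
By the definition of the leading term,
$$\Phi_1(\theta,t)=\frac{\theta^k}{k!}\,\lambda(s)(\sigma(t))+O(\theta^{k+1}).$$
So $\Phi_1$ is non-zero and divisible by $\theta^k$, and its order $j$ along $C$ satisfies $j\le\ord_C\lambda(s)$. Each $\Phi_\zeta$ is the analytic continuation of $\Phi_1$ along a loop in the regular part of $C$, and therefore has the same order $j$ along $C$.

It follows that $\Phi$ induces a non-zero section of $A^{\otimes m\ell}(-mjC)|_C$ which vanishes to order at least $k$ at $o$. Taking degrees,
\begin{equation}\label{eq:curve}
k\le m\ell\,A\cdot C-mj\,C^2.
\end{equation}

\medskip
\noindent\textit{Step 3.} By Lemma \ref{lemma:order}, we may take $\ell/k$ arbitrarily small. Then \eqref{eq:curve} forces $C^2<0$, and gives
$$\frac{\ord_C\lambda(s)}k\ge\frac1{m|C^2|}\Big(1-\frac{m\ell}k\,A\cdot C\Big).$$
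The divisor of $\lambda(s)$ is effective and linearly equivalent to $kK_\sF+2\ell A$. Letting $\ell/k$ tend to $0$, we conclude that $K_\sF-\frac1{m|C^2|}C$ is pseudo-effective.
\end{proof}

\end{document}
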